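\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\vp}{\varphi}
\newcommand{\Int}{\operatorname{int}}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Homotopy classes of stable Hamiltonian structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Stable Hamiltonian structures are the common generalization of contact forms and symplectic mapping tori on which symplectic field theory is built. We classify them up to homotopy on every closed oriented three-manifold: the cohomology class and the homotopy class of the plane field are the only invariants. In all dimensions we show that every formal class occurs, that formally homotopic contact forms are homotopic as stable Hamiltonian structures, and that Hamiltonian mapping tori of rational symplectic manifolds deform to structures whose Reeb flow is that of an overtwisted contact form. In particular, contact homology does not extend to a homotopy invariant of stable Hamiltonian structures.
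\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Symplectic field theory and stable homotopies}

Let $V$ be a closed connected oriented manifold of dimension $2n+1\geq 3$. An \emph{almost contact structure} on $V$ is a pair of a two-form $\omega$ and a one-form $\lambda$ with $\lambda\wedge\omega^n>0$. It is a \emph{stable Hamiltonian structure} if in addition
\[ d\omega=0,\qquad \ker\omega\subset\ker d\lambda. \]
We then say that $\lambda$ \emph{stabilizes} $\omega$. The Reeb field $R$ is given by $R\in\ker\omega$ and $\lambda(R)=1$. A positive contact form $\alpha$ gives the example $(d\alpha,\alpha)$, and a symplectic mapping torus gives an example with $d\lambda=0$. These are the structures for which the compactness theorem [BEHWZ] of symplectic field theory (SFT, [EGH]) holds.

For a contact form the output of SFT depends only on the deformation class. Fabert [F] computed the full contact homology of the mapping torus of a Hamiltonian diffeomorphism of a symplectically aspherical manifold $M$, and here too the answer does not depend on the Hamiltonian. One would like to know of which object SFT is an invariant in general. The obvious candidate is the class of $(\omega,\lambda)$ under \emph{stable homotopy}, by which we always mean a smooth path $(\omega_t,\lambda_t)$ of stable Hamiltonian structures along which $[\omega_t]\in H^2(V;\R)$ is constant.

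The study of stable homotopy classes was begun by Cieliebak and Volkov. In dimension three they proved a structure theorem, the discreteness of the set of classes and an existence result in every cohomology class [CV1], and they showed that each class contains a structure supported by an open book [CV2]. In higher dimensions, existence in rational cohomology classes follows from [MNW] together with [BEM]. If stability is dropped, closed two-forms of maximal rank satisfy an $h$-principle [McD]. Stable ones were expected to be more rigid: in [CV1], homotopy invariance of SFT is proposed as the means to separate the tight contact structure on $S^3$ from the overtwisted ones. The dynamics of these structures has been studied intensively since, see [CR], [CEP], but to our knowledge the classification problem has remained open, even on $S^3$.

\subsection{Main theorem and outline of the proof}

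For $\eta\in H^2(V;\R)$ let $\mathcal S_\eta(V)$ be the set of stable homotopy classes with $[\omega]=\eta$, and let $\mathcal A(V)$ be the set of homotopy classes of almost contact structures. In dimension three, $\mathcal A(V)$ is the set of homotopy classes of cooriented plane fields.

\begin{maintheorem}
Let $V$ be as above and let $\eta\in H^2(V;\R)$.
\begin{itemize}
\item[(a)] If $\dim V=3$, the forgetful map $\mathcal S_\eta(V)\to\mathcal A(V)$ is a bijection.
\item[(b)] In every dimension this map is surjective.
\item[(c)] In every dimension, two positive contact forms on $V$ are stably homotopic if and only if they define the same element of $\mathcal A(V)$.
\item[(d)] The mapping torus of a Hamiltonian diffeomorphism of a closed symplectic manifold with rational symplectic class is stably homotopic to a structure $(\Omega,\alpha)$ in which $\alpha$ is an overtwisted contact form.
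\end{itemize}
\end{maintheorem}

For instance, stable Hamiltonian structures on $S^3$ are classified by the Hopf invariant of the Reeb field. On any closed oriented three-manifold, every structure with exact $\omega$ is stably homotopic both to a positive and to a negative contact form. We do not know whether the map in (b) is injective in dimension five and higher.

\begin{corollary}
In every odd dimension $\geq3$ the standard contact form on the sphere is stably homotopic to an overtwisted one. Hence no invariant of stable homotopy classes agrees with contact homology on contact forms.
\end{corollary}

This does not affect the computation in [F], where the one-form $\lambda$ is fixed in all deformations. It shows that some restriction on the deformations cannot be avoided.

The proof starts from regions in which $\omega$ is described by an immersed plane curve. Curves that move counterclockwise around the origin give contact forms, while every regular homotopy gives a stable homotopy. In dimension three this description is taken from [CV1]. Our main observation is that such a homotopy, performed inside a Darboux ball, can make the \emph{surrounding} contact region overtwisted, at the price of a thin tube on which the structure is not of contact type. The $h$-principle for overtwisted structures then applies in the complement of the tube, and afterwards the tube can be removed again. This proves a relative version of (c).

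In dimension three it follows that even the turning number of the plane curve can be changed. With this freedom we convert all pieces in the structure theorem into positive contact pieces and join them, until the class $\eta$ is carried by a neighborhood of a link. Two structures of this kind are easy to compare, because their links can be made disjoint.

The paper is organized as follows. Section 2 treats the plane curves and section 3 the contact regions. In section 4 we obtain the normal form in dimension three. Section 5 contains the constructions behind (b) and (d), and section 6 completes the proof.

\section{Necks}

\subsection{Stabilizing forms}

We call $\omega$ \emph{stable} if it has a stabilizing form. The stabilizing forms of $\omega$ form a convex set, so the stable homotopy class depends only on $\omega$, and we write $\omega\simeq\omega'$ if the classes agree. Reversing the orientation merely replaces $\lambda$ by $-\lambda$. Contact forms are positive unless stated otherwise. Two of them are \emph{formally homotopic} if they are homotopic as almost contact structures.

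On a compact manifold $W$ with boundary, a stable homotopy is \emph{rel boundary} if $\omega_t=\omega_0+d\mu_t$, where $\mu_t$ vanishes near $\del W$, and $\lambda_t$ is independent of $t$ near $\del W$.

A closed two-form $\sigma$ is \emph{basic} for a contact form $\alpha$ if the Reeb field of $\alpha$ lies in its kernel.

\begin{lemma}\label{basic}
Let $\sigma$ be basic for a contact form $\alpha$ on $V$. For large $C$, the pair $(C\,d\alpha+\sigma,\alpha)$ is a stable Hamiltonian structure in the formal class of $\alpha$. Its stable homotopy class depends only on $\alpha$ and $[\sigma]$.
\end{lemma}

\begin{proof}
For $\sigma$ in a compact convex set of basic forms and all large $C$ we have $\alpha\wedge(C\,d\alpha+\sigma)^n>0$, and the kernel of $C\,d\alpha+\sigma$ is that of $d\alpha$. Now use linear paths.
\end{proof}

\subsection{Plane curves and regular homotopies}

Put $S^1=\R/\Z$. Let $(N,\beta)$ be a closed manifold of dimension $2n-1$ with a contact form; for $n=1$ we take $(S^1,d\vt)$. On $N\times[a,b]\times S^1$, with coordinates $r,\vp$ on the last two factors, a curve $h=(h_1,h_2):[a,b]\to\R^2$ defines
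\[ \alpha_h=h_1(r)\,\beta+h_2(r)\,d\vp. \]
For two curves $g,h$ one computes
\[ \alpha_g\wedge(d\alpha_h)^n=n\,h_1^{n-1}\det(g,h')\;\beta\wedge(d\beta)^{n-1}\wedge dr\wedge d\vp. \]
We call $h$ \emph{admissible} if it is an immersion and, in case $n\geq2$, satisfies $h_1>0$. The kernel of $d\alpha_h$ is then spanned by $X=h_2'R_\beta-h_1'\del_\vp$, and $\alpha_g$ stabilizes $d\alpha_h$ exactly when
\begin{equation}\label{stab}
\det(g,h')>0,\qquad\det(g',h')=0.
\end{equation}
We then call $g$ a \emph{stabilizing curve}. If $\det(h,h')>0$, then $\alpha_h$ is a contact form and we call $h$ a \emph{contact curve}.

Write $h'=|h'|(-\sin\tau,\cos\tau)$ with a real function $\tau$. The \emph{turning} of $h$ is $\tau(b)-\tau(a)$, and $h$ \emph{twists} at $r$ if $\tau'(r)\neq0$. Our standard example is
\[ h^0(r)=(1-r^2,\;r),\qquad 0\leq r<1. \]
This is a contact curve which twists everywhere. If $r=\pi|z|^2$ and $2\pi\vp=\arg z$ on a disk $D^2$, then $\alpha_{h^0}$ is a smooth contact form on $N\times D^2$. Up to a radial reparametrization its kernel is $\ker(\beta+r\,d\vp)$, the standard neighborhood of a contact submanifold with trivial normal bundle.

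\begin{lemma}\label{neck}
Let $h$ be admissible and twist at $a$ and $b$.
\begin{itemize}
\item[(i)] Any germs of stabilizing curves at $a$ and $b$ extend to a stabilizing curve on $[a,b]$.
\item[(ii)] Let $\tilde h$ be admissible, agree with $h$ near $a$ and $b$, and have the same turning. Then $d\alpha_h$ and $d\alpha_{\tilde h}$ are stably homotopic rel boundary, with any prescribed germs of stabilizing curves at the ends.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\nu=(\cos\tau,\sin\tau)$, $\nu^\perp=h'/|h'|$ and $p=\langle g,\nu\rangle$. Then \eqref{stab} says that $p>0$ and $p'=\tau'\langle g,\nu^\perp\rangle$. So $g=\nu$ is always a stabilizing curve. Where $\tau'\neq0$, the stabilizing curves are precisely
\[ g=p\,\nu+(p'/\tau')\,\nu^\perp \]
with an arbitrary positive function $p$. For (i), interpolate near each end between the given $p$ and the constant $1$, and use $g=\nu$ in the middle.

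For (ii), the Whitney--Graustein theorem for arcs gives a regular homotopy $h_t$ from $h$ to $\tilde h$ which is fixed near the ends. For $n\geq2$ we apply it in the half-plane $\{h_1>0\}$. Use the curves $\nu_t$, modified as in (i) within the fixed region.
\end{proof}

\section{Contact regions}

\subsection{Overtwisted contact structures}

We use the following results. For the neighborhood theorems and other standard facts of contact topology we refer to [Ge].

\begin{theorem}[{[E], [BEM]}]\label{bem}
Let $W$ be a compact connected manifold of odd dimension $\geq3$, possibly with boundary.
\begin{itemize}
\item[(i)] An almost contact structure which is given by a contact form near a closed subset $A\neq W$ is homotopic, relative to a neighborhood of $A$, to a contact form. This form can be chosen overtwisted.
\item[(ii)] Suppose that two contact forms are joined by a formal homotopy which is constant near $\del W$ and on an overtwisted open subset. Then they are joined by a path of contact forms which is constant near $\del W$.
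\end{itemize}
\end{theorem}

\begin{theorem}\label{large}
Let $n\geq2$.
\begin{itemize}
\item[(i)] {\rm[CPP]} Every contact manifold of dimension $2n+1$ contains an overtwisted sphere $S^{2n-1}$ as a contact submanifold.
\item[(ii)] {\rm[CMP]} If $(N^{2n-1},\beta)$ is overtwisted, then so is $(N\times D^2,\beta+r\,d\vp)$ for every disk $D^2$ of sufficiently large area.
\end{itemize}
\end{theorem}

Part (i) is the existence $h$-principle for isocontact embeddings in codimension two. It is applied to a standard sphere $S^{2n-1}$ in a Darboux ball and to the overtwisted structure in the same formal class.

\subsection{How to make a contact region overtwisted}

\begin{lemma}\label{ball}
Let $\alpha$ be a contact form on a closed ball $B$. There are a closed tubular neighborhood $K\subset\Int B$ of a submanifold of codimension two and a stable homotopy rel boundary from $(d\alpha,\alpha)$ to a structure $(\omega',\lambda')$ such that $\omega'=d\lambda'$ on $B\setminus\Int K$, and the contact form $\lambda'$ on $B\setminus K$ is overtwisted.
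\end{lemma}

\begin{proof}
For $n=1$ let $N\subset\Int B$ be a transverse unknot, framed by a spanning disk. For $n\geq2$ let $N\subset \Int B$ be an overtwisted sphere as in theorem \ref{large}; its normal bundle is trivial since $H^2(N;\Z)=0$. After multiplying $\alpha$ by a positive function, which is a homotopy of contact forms, we have $\alpha=\alpha_{h^0}$ on a tube around $N$. Fix $0<a<c<b$ within this tube.

Choose a contact curve $h$ on $[c,b]$ which agrees with $h^0$ near $b$, twists at $c$, and has the following property.
\begin{itemize}
\item If $n=1$, then $h_1(r_*)=0$ for some $r_*\in(c,b)$.
\item If $n\geq2$, then $h_1>0$, and $y=h_2/h_1$ increases from $y(c)=-L$, where $L$ is large.
\end{itemize}
In both cases one just continues $h^0$ backwards in the clockwise direction. Extend $h$ to an admissible curve on $[a,b]$ which agrees with $h^0$ near $a$. By inserting small loops in $(a,c)$ we give it the same turning as $h^0$. By lemma \ref{neck}, $(d\alpha,\alpha)$ is stably homotopic to a structure $(\omega',\lambda')$ with $\omega'=d\alpha_h$ for $a\leq r\leq b$ and $\lambda'=\alpha_h$ for $c\leq r\leq b$, and nothing changes outside this shell. Put $K=\{r\leq c\}$.

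If $n=1$, the spanning disk can be taken to meet the tube in $\{\vp=0\}$. Its part outside $\{r<r_*\}$ is a disk in $B\setminus K$ which is tangent to $\ker\lambda'$ along its boundary, so it is an overtwisted disk.

If $n\geq2$, then $B\setminus K$ contains $N\times(-L,0)\times S^1$ with the structure $\ker(\beta+y\,d\vp)$. Every disk of area less than $L$ has an area-preserving embedding into the annulus $(-L,0)\times S^1$. On it $y\,d\vp$ differs from the standard primitive by an exact form $dk$, and this difference is removed by applying the time-$k(z)$ Reeb flow of $\beta$ on $N\times\{z\}$. So $B\setminus K$ is overtwisted by theorem \ref{large}.
\end{proof}

\begin{proposition}\label{flex}
Let $W$ be compact and connected. Let $\alpha_0,\alpha_1$ be contact forms on $W$ which are joined by a formal homotopy that is constant near $\del W$. Then $(d\alpha_0,\alpha_0)$ and $(d\alpha_1,\alpha_1)$ are stably homotopic rel boundary.
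\end{proposition}

\begin{proof}
We first make the formal homotopy $J_t$ constant on a ball. We may pull back $\alpha_1$ by isotopies supported near an interior point $x$. The group $GL^+(T_xW)$ acts transitively on the linear almost contact structures, so we can arrange that $J_t(x)$ is constant. By Darboux's theorem for contact forms there is then a germ $\psi$ with $\psi^*\alpha_1=\alpha_0$, $\psi(x)=x$ and $d\psi(x)=\mathrm{id}$. Here we use that every linear symplectic map of the contact plane is induced by an automorphism of the Darboux model. This germ is realized by an isotopy which is tangent to the identity at $x$. Thus we may assume that $\alpha_0=\alpha_1$ near $x$ and that $J_t(x)$ is constant. Near $x$ all $J_t$ are close to $J_0$, and linear interpolation with a cutoff function makes $J_t=J_0$ on a small ball $B$.

Apply lemma \ref{ball} on $B$ to both forms. The results agree near $K$, and on the connected manifold $W'=W\setminus\Int K$ they are given by contact forms $\alpha_0',\alpha_1'$. These are joined by the formal homotopy which is $J_t$ outside $B$ and constant on $B\setminus\Int K$. Since $B\setminus K$ is overtwisted, theorem \ref{bem}(ii) gives a path of contact forms $\alpha_t'$ which is constant near $\del W'$. Extending $(d\alpha_t',\alpha_t')$ by $(\omega',\lambda')$ on $K$ gives a stable homotopy on $W$.
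\end{proof}

\section{Dimension three}

In this section $\dim V=3$ and $\omega$ is stable.

\subsection{Twisting tori}

Suppose that $\omega=d\alpha_h$ on an open set $S^1\times I\times S^1$. A level torus of $r$ at which $h$ twists is a \emph{twisting torus}. A region $\{a\leq r\leq b\}$ bounded by two twisting tori is a \emph{neck}.

\begin{lemma}\label{glue}
Let $W\subset V$ be a compact domain bounded by twisting tori.
\begin{itemize}
\item[(i)] A stabilizing form for $\omega|_W$ can be changed by an exact form, supported in a collar of $\del W$, into a stabilizing form of the type $\alpha_g$ near $\del W$.
\item[(ii)] If $\omega|_W$ is stably homotopic rel boundary to $\omega_1$, then $\omega\simeq\omega_1\cup\omega|_{V\setminus W}$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Write $d\lambda=f\omega$. Since $df\wedge\omega=0$, the function $f$ is constant along the orbits of $X$. In a collar where $h$ twists, the tori of irrational slope are dense, so $f=f(r)$. Choose $g$ with $g'=fh'$, and choose the constant of integration so that $\lambda-\alpha_g=dk$ is exact. The function $\alpha_g(X)$ is the average of $\lambda(X)$ over each torus, so it is positive. If $\chi(r)$ is a cutoff function equal to $1$ near $\del W$, then $\lambda-d(\chi k)$ takes the value $(1-\chi)\lambda(X)+\chi\,\alpha_g(X)>0$ on $X$.

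(ii) Apply (i) to the stabilizing forms of the homotopy, which are constant near $\del W$, and to a stabilizing form on the closure of $V\setminus W$. Join them across $\del W$ by lemma \ref{neck}(i).
\end{proof}

\begin{lemma}\label{free}
The stable homotopy class of $\omega$ does not change if the curve $h$ of a neck is replaced by any immersion which agrees with $h$ near the ends.
\end{lemma}

\begin{proof}
The two turnings differ by a multiple of $2\pi$. By lemmas \ref{neck} and \ref{glue} it suffices to show that the turning can be increased by $2\pi$. Take a short interior interval on which $h$ twists, and $c\in\R^2$ such that $h+c$ is a contact curve on it. Let $\tilde h+c$ be a contact curve on this interval with the same germs at its ends, which makes one additional full turn around the origin. Its turning is larger by $2\pi$.

The forms $\alpha_{h+c}$ and $\alpha_{\tilde h+c}$ are homotopic rel boundary through nowhere vanishing forms $g_1(r)\,d\vt+g_2(r)\,d\vp+g_3(r)\,dr$, because $\R^3\setminus\{0\}$ is simply connected. So they are formally homotopic, and proposition \ref{flex} and lemma \ref{glue} apply.
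\end{proof}

\subsection{Decomposition into positive pieces}

\begin{definition}
A \emph{decomposition} of $\omega$ is a finite, possibly empty, set of disjoint necks such that the closure $W$ of each complementary component, called a \emph{piece}, is of one of three types:
\begin{itemize}
\item \emph{positive}: $\omega|_W=d\alpha$ with $\alpha\wedge d\alpha>0$;
\item \emph{negative}: $\omega|_W=d\alpha$ with $\alpha\wedge d\alpha<0$;
\item \emph{flat}: $\omega|_W$ is stabilized by a closed one-form.
\end{itemize}
\end{definition}

By lemma \ref{glue}(i) we may assume in the first two cases that $\alpha=\alpha_{h+c}$ near each boundary torus, where $h$ is the curve of the adjacent neck and $c\in\R^2$. We start from the structure theorem of Cieliebak and Volkov.

\begin{theorem}[{[CV1], section 4}]\label{structure}
There are a stabilizing form $\lambda$ for $\omega$, a compact domain $Y\subset V$ and finitely many disjoint regions $U_i\cong[0,1]\times T^2$ with the following properties. The interiors of $Y$ and of the $U_i$ cover $V$. On each component of $Y$ one has $d\lambda=c\,\omega$ for a constant $c$. On each $U_i$ both forms are $T^2$-invariant and $\ker\omega$ is tangent to the tori.
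\end{theorem}

\begin{lemma}\label{dec}
After a stable homotopy, $\omega$ has a decomposition.
\end{lemma}

\begin{proof}
On $U_i$ we have $\omega=d\alpha_h$ for an immersion $h$, and a collar of each end of $U_i$ lies in $Y$. If $\xi$ is a $C^1$-small curve supported in such a collar, then $(\omega+t\,d\alpha_\xi,\lambda+tc\,\alpha_\xi)$ is a stable homotopy which preserves the relation $d\lambda=c\,\omega$ there. For suitable $\xi$ the curve $h+\xi$ twists at some point of the collar. Shorten $U_i$ so that it ends at such points. The pieces then lie in $Y$, and their types are given by the signs of the constants $c$.
\end{proof}

The next step uses open books, as does [CV2]. We need Giroux's theorem [Gi] in the following form, see [BEV]: every positively transverse link in a closed contact three-manifold is part of the binding of a supporting open book. Moreover, the contact form is joined, through contact forms that are positive on the binding, to a Thurston--Winkelnkemper form $\alpha_1$. The form $d\alpha_1$ is positive on the open pages, and $\alpha_1=\alpha_{h^0}$ near each binding component, in coordinates in which $\vp$ is the projection of the open book.

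\begin{lemma}\label{neg}
After a stable homotopy, $\omega$ has a decomposition into positive and flat pieces.
\end{lemma}

\begin{proof}
Let $(W,\alpha)$ be a negative piece, and orient it by $\alpha\wedge d\alpha$. Attach a solid torus to each boundary component, and continue the curve $h+c$ over it as a contact curve which equals $h^0$ near the core. This gives a closed contact manifold $(\hat W,\alpha)$ in which the cores form a transverse link $\Gamma$. Take a supporting open book whose binding contains $\Gamma$, and a form $\alpha_1$ as above.

After an isotopy preserving $\Gamma$, the two systems of coordinates near $\Gamma$ differ only by a change of framing $\vp\mapsto\vp+j\vt$. Fix $\rho>0$ so small that this and $\alpha_1=\alpha_{h^0}$ hold for $r\leq3\rho$. Near $\Gamma$ we then have $\alpha_1=\alpha+jr\,d\vt$. Cutting off the last term very close to $r=0$ preserves the contact condition, so we may assume $\alpha_1=\alpha$ near $\Gamma$. The cooriented planes that are positively transverse to a given vector form a contractible set. Hence the formal homotopy from $\alpha$ to $\alpha_1$ can be made constant on the tubes $\{r\leq2\delta\}$ around $\Gamma$, for some $\delta\ll\rho$. Let $W_\delta$ be $\hat W$ with the tubes $\{r<\delta\}$ around $\Gamma$ removed.

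Now $W_\delta$ is $W$ with collars attached, and on these $d\alpha$ is given by immersed curves. By lemma \ref{free} we may change the curves in the necks adjacent to $W$ so that they begin with these immersions. Then $(W_\delta,d\alpha)$ is embedded in $(V,\omega)$ and bounded by twisting tori. By proposition \ref{flex} and lemma \ref{glue} we may replace $d\alpha$ by $d\alpha_1$ on $W_\delta$.

The complement of the tubes $\{r<2\rho\}$ around the binding is flat, since $d\alpha_1$ is an area form on the pages. Around $\Gamma$ we add the shells $\{\delta\leq r\leq2\rho\}$ to the adjacent necks. Around every other binding component we take $\{\rho\leq r\leq2\rho\}$ as a new neck. The solid torus $\{r\leq\rho\}$ is flat, being stabilized by $\pm d\vt$.
\end{proof}

\begin{lemma}\label{flat}
After a stable homotopy, $\omega$ has a decomposition into positive pieces.
\end{lemma}

\begin{proof}
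Let $W$ be a flat piece. Approximate its closed stabilizing form by one with rational periods and rescale. We obtain $\vt:W\to S^1$, surjective on fundamental groups, with $d\vt\wedge\omega>0$. Since $\ker\omega$ is tangent to $\del W$, this is a fiber bundle, and its fibers are connected. A section can be modified by any loop in a fiber. So there are disjoint sections $\Gamma_1,\dots,\Gamma_l\subset\Int W$ whose classes span $H_1(W;\R)$.

Near $\Gamma_i$ choose coordinates $(\vt,x,y)$ in which $\omega$ restricts to $dx\wedge dy$ on the fibers. As $\omega$ is closed, it has the form of a Hamiltonian mapping torus,
\[ \omega=dx\wedge dy+dH\wedge d\vt. \]
Every compactly supported deformation of $H$ is a stable homotopy rel boundary on $W$, stabilized by $d\vt$. So we may assume $H=1-r^2$, that is $\omega=d\alpha_{h^0}$, for $r\leq3\rho$. We take $\{\rho\leq r\leq2\rho\}$ as a new neck. The solid torus $\{r\leq\rho\}$ is positive.

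Let $W'$ be $W$ without the tubes $\{r<2\rho\}$. The form $\omega$ vanishes on $\del W$, so its class comes from $H^2(W,\del W;\R)\cong H_1(W;\R)$. It is therefore a real combination of the duals of the $\Gamma_i$, and $\omega|_{W'}=d\mu$ is exact. For large $C$, the primitive $\mu+C\,d\vt$ is a positive contact form on $W'$.
\end{proof}

\subsection{Normal form}

\begin{proposition}\label{normal}
There are a contact form $\alpha$ on $V$ and a link $\Gamma\subset V$ with the following property. Every neighborhood of $\Gamma$ contains the support of a basic form $\sigma$ such that $\omega\simeq C\,d\alpha+\sigma$ for all large $C$.
\end{proposition}

\begin{proof}
Take a decomposition into positive pieces, and consider a neck with curve $h:[a,b]\to\R^2$ in positively oriented coordinates. The contact forms of the adjacent pieces are given by $h+c_-$ near $a$ and $h+c_+$ near $b$. Join these germs by a contact curve $g$ which runs along a segment of each of the four sides of a square centered at the origin, with sides parallel to the axes. The forms $\alpha_g$ extend the contact forms of the pieces to a contact form $\alpha$ on $V$.

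The directions of the four segments are $\pm e_1,\pm e_2$. So there is a function $\kappa\geq1$, with $\kappa-1$ supported in the interior of the segments, such that
\[ \int_a^b(\kappa-1)\,g'\,dr=c_--c_+. \]
Then $h(a)+\int_a^r\kappa g'$ is an immersion which agrees with $h$ near both ends. By lemma \ref{free}, $\omega\simeq d\alpha+\sigma_0$ with the basic form $\sigma_0=(\kappa-1)\,d\alpha$. Since $\alpha$ stabilizes $C\,d\alpha+\sigma_0$ for all $C\geq1$, these forms all lie in the class of $\omega$.

Over each segment the Reeb orbits of $\alpha$ are the fibers of a circle bundle over an annulus, and $\sigma_0$ is the pullback of a compactly supported two-form on the annulus. Replace that two-form by one with the same integral and support near a chosen point. This gives a basic form $\sigma$ cohomologous to $\sigma_0$ and supported as close as we like to the link $\Gamma$ of fibers over the chosen points. Now apply lemma \ref{basic}.
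\end{proof}

\section{Higher dimensions}

\subsection{Contact forms with basic second cohomology}

For one rational class, basic representatives are constructed in [MNW] from contact submanifolds of codimension two. To reach all real classes we treat a whole basis at once.

\begin{proposition}\label{exist}
Every element of $\mathcal A(V)$ contains a contact form for which every class in $H^2(V;\R)$ has a basic representative.
\end{proposition}

\begin{proof}
\emph{Step 1: model forms.} On $\C^k$, $0\leq k\leq n$, write $w_l=\sqrt{r_l}\,e^{2\pi i\vp_l}$. Let $\chi$ be a function equal to $1$ near $0$ and to $0$ on $[1/2,\infty)$. Define smooth one-forms by
\[ A^k_k=0,\qquad A^k_l=(1-\chi(r_{l+1}))\,d\vp_{l+1}+\chi(r_{l+1})\,A^k_{l+1}\quad(0\leq l<k), \]
\[ \mu^k_m=\sum_{l=m+1}^k\eps_l\,r_l\,(d\vp_l-A_l^k),\qquad\mu^k=\mu_0^k. \]
The forms $A^k_m$ and $\mu^k_m$ involve only $w_{m+1},\dots,w_k$. The form $d\mu^k_{m-1}$ is nondegenerate in its variables exactly when $d\mu^k_m-\eps_mr_m\,dA^k_m$ is. Hence we can choose $0<\eps_1\ll\dots\ll\eps_n$ such that all $d\mu^k_m$ are symplectic on the polydisks $\{r_l\leq2\}$. Where $r_{m+1}>1/2$, put $w'=e^{-2\pi i\vp_{m+1}}(w_1,\dots,w_m)$. There $A^k_m=d\vp_{m+1}$, and the recursion gives
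\begin{equation}\label{compat}
A_0^k=A_0^m(w')+d\vp_{m+1},\qquad\mu^k=\mu^m(w')+\mu^k_m.
\end{equation}

\emph{Step 2: a covering of $V$.} Let $L_1,\dots,L_b$ be Hermitian line bundles whose Chern classes span $H^2(V;\R)$. Choose sections $s_{j,1},\dots,s_{j,n+1}$ of $L_j$ such that every subfamily of the $s_{j,l}$ is jointly transverse to zero, and put $r_{j,l}=|s_{j,l}|^2$. From now on $k=(k_1,\dots,k_b)$ is a multi-index with $0\leq k_j\leq n$. Define
\[ Z_k=\{\,r_{j,l}\leq1\text{ for }l\leq k_j\text{ and }r_{j,k_j+1}\geq1,\text{ for all }j\,\}. \]
Where the sections $s_{j,k_j+1}$ are nonzero, trivialize $L_j$ by $s_{j,k_j+1}/|s_{j,k_j+1}|$. The sections $s_{j,l}$ with $l\leq k_j$ then form a map $w_k$ to $\C^{|k|}$. Let $\mu^k$ be the sum of the forms $\mu^{k_j}$ on the factors.

For $x\in V$ let $k(x)_j$ be the number of initial sections $s_{j,1},s_{j,2},\dots$ that vanish at $x$. By transversality $|k(x)|\leq n$, and $w_{k(x)}$ is a submersion on a compact neighborhood of $x$. Cover $V$ by finitely many such neighborhoods, and multiply all sections by a large constant so that $r_{j,k(x)_j+1}>2$ on each of them. Then the sets $Z_k$ with $|k|\leq n$ cover $V$, and the others are empty.

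If $Z_k$ meets the neighborhood of $x$, then $k\leq k(x)$. Moreover, $w_k$ and the functions $r_{j,k_j+1}$ that are close to $1$ are independent functions of $w_{k(x)}$. So $w_k$ makes $Z_k$ a bundle over the closed unit polydisk. Its fibers are compact manifolds with corners, and the union of their boundaries is
\[ \del'Z_k=Z_k\cap\{r_{j,k_j+1}=1\text{ for some }j\}. \]
By \eqref{compat}, the local operators $d-2\pi iA_0^{k_j}$ define a connection on $L_j$. Its Chern form $\sigma_j$ is a pullback under $w_k$ near each $Z_k$.

\emph{Step 3: split forms.} Call a positive contact form $\alpha$ \emph{$k$-split} near a point of $Z_k$ if there are local coordinates $(y,w_k)$ in which
\[ \alpha=\beta(y)+\mu^k(w_k) \]
with a contact form $\beta$. Its Reeb field then lies in $\ker dw_k$, so all $\sigma_j$ are basic. The leaves $\{y=\mathrm{const}\}$ do not depend on the coordinates, since they are tangent to $\ker\beta\cap\ker d\beta$ for $\beta=\alpha-w_k^*\mu^k$.If $k\leq k'$, then by \eqref{compat} a $k'$-split form is $k$-split near $Z_k\cap Z_{k'}$, and its $k$-leaves are tangent to the levels of $r_{j,k_j+1}$ whenever $k_j<k_j'$. It remains to construct $\alpha$ in the given formal class which is $k$-split near every $Z_k$.

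\emph{Step 4: induction.} Let $Y_d=\bigcup_{|k|\geq d}Z_k$, so that $Y_{n+1}=\emptyset$ and $Y_0=V$. Suppose that an almost contact structure $J$ in the given class agrees near $Y_{d+1}$ with a contact form $\alpha$ that is split as required. Let $|k|=d$. The set $Z_k$ meets $Y_{d+1}$ exactly in $\del'Z_k$, and it meets the other sets of the same depth $d$ only there.

A point of $\del'Z_k$ lies in a set $Z_{k'}$ with maximal $k'\geq k$, and $k'_j>k_j$ for every $j$ with $r_{j,k_j+1}=1$ at this point. By step 3 the leaves therefore form a flat connection near $\del'Z_k$, tangent to all faces. Extend it to a connection on the whole bundle, over a slightly larger polydisk $P$, and use radial parallel transport. We obtain a trivialization $F\times P$ in which $\alpha=\beta+\mu^k$ near $\del F\times P$, for a contact form $\beta$ defined near $\del F$.

Let $\dim F=2a+1$. The space of linear almost contact structures in this dimension is homotopy equivalent to $G_a=SO(2a+1)/U(a)$. The fibrations $G_a\to G_{a+1}\to S^{2a+2}$ show that the pair $(G_n,G_a)$ is $(2a+1)$-connected. Since $P$ is contractible, obstruction theory deforms $J$, relative to a neighborhood of $\del F\times P$, to the sum of $(d\mu^k,\mu^k)$ and an almost contact structure on $F$ which extends $\beta$. By theorem \ref{bem}(i) we may take the latter to be a contact form. (For $a=0$, $F$ is a union of circles and there is nothing to prove.) Cut off this homotopy near $F\times\del P$ and do the same for every $k$ with $|k|=d$. This gives the inductive hypothesis for $Y_d$.
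\end{proof}

\subsection{Hamiltonian mapping tori}

\begin{proposition}\label{torus}
Let $(M^{2n},\omega)$ be closed and symplectic with $[\omega]$ rational. Then $(\omega,d\vt)$ on $S^1\times M$ is stably homotopic to a structure $(\Omega,\alpha)$ such that $\alpha$ is a contact form, overtwisted if $n\geq1$, and
\begin{equation}\label{dom}
\alpha\wedge(\Omega+s\,d\alpha)^n>0\quad\text{for all }s\geq0.
\end{equation}
\end{proposition}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. We may assume that $M$ is connected. After rescaling, $[\omega]$ is Poincar\'e dual to a symplectic submanifold $D$ of codimension two [D].

Let $L$ be the Hermitian line bundle with a section cutting out $D$ whose derivative identifies the normal bundle unitarily with $L|_D$. Give $L$ a connection of curvature $-2\pi i\omega$. It determines a primitive $\mu$ of $\omega$ on $M\setminus D$, and a connection form $\theta$ on the normal circle bundle with $d\theta=-\omega|_D$. By the symplectic neighborhood theorem, $\omega=d((r-1)\theta)$ on a punctured tube around $D$. The periods of the closed form $\mu-(r-1)\theta$ tend to zero as $r\to0$, so it is exact. We may thus assume $\mu=(r-1)\theta$ for $0<r\leq2\rho<1$.

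Let $(\omega_t,\lambda_t)$ be the stable homotopy on $N=S^1\times D$ given by induction. As $[\omega_t]$ is constant, there is a path of connection forms $\theta_t$ with $\theta_0=\theta$ and $d\theta_t=-\omega_t$. For $\eps>0$ and a function $y(r)$ with $y'>0$ put, on the tube $\{r\leq 2\rho\}$ around $N$,
\[ \beta_{t,y}=\eps\lambda_t+y\,\theta_t,\qquad d\beta_{t,y}=\eps\,d\lambda_t-y\,\omega_t+y'\,dr\wedge\theta_t. \]
The two-form extends smoothly over $N$. Suppose that
\begin{equation}\label{cone}
\lambda_t\wedge(\eps\,d\lambda_t-v\,\omega_t)^{n-1}>0
\end{equation}
for all values $v$ of $y$. Then $\beta_{t,y}$ is a contact form away from $N$, and the kernel of $d\beta_{t,y}$ is everywhere spanned by the horizontal lift of the Reeb field of $(\omega_t,\lambda_t)$. So $d\beta_{t,y}$ is stabilized by $\eps\lambda_t+g(r)\theta_t$ for \emph{any} function $g$ with $g(0)=0$. We always take $g=y$ near $[\rho,2\rho]$.

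Fix $\eps$ so small that \eqref{cone} holds for all $t$ and $-1\leq v\leq2\rho-1$. By the inductive hypothesis it holds for $t=1$ and $-1\leq v\leq\delta$, for some $\delta>0$. Consider the following path. First let $t$ run from $0$ to $1$, with $y=r-1$. Then deform $y$ linearly to a function $y_1$ with $y_1'>0$, $y_1(0)=-1$ and $0<y_1(\rho)<y_1(2\rho)\leq\delta$.

We extend this path over the connected manifold $W=(S^1\times M)\setminus\{r<\rho\}$. Initially $\eps\,d\vt+\mu$ is a contact form on $W$ which equals $\beta_{t,y}$ on the collar $\{\rho\leq r\leq2\rho\}$. Whenever we have such a form, we can follow the path for a short time by cutting off the change of $\beta_{t,y}$ within the collar, since the contact condition is open. The length of this time interval depends only on the compact family $\beta_{t,y}$.

The resulting form is formally homotopic rel boundary to an almost contact structure given by the new $\beta_{t,y}$ on the whole collar. By theorem \ref{bem}(i) it is then formally homotopic to an overtwisted contact form with this property, and we pass to that form by proposition \ref{flex}. After finitely many steps we reach the end of the path. The cohomology class stays constant: since $y(0)=-1$ throughout, the differences of the forms $\beta_{t,y}$ extend smoothly over $N$.

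Finally choose $g$ with $g'>0$, $g(0)=0$ and $g=y_1$ near $[\rho,2\rho]$. Then the stabilizing form $\alpha$, which is $\beta_{1,g}$ on the tube, is an overtwisted contact form. On $W$ we have $\Omega=d\alpha$. On the tube $\Omega+s\,d\alpha=(1+s)\,d\beta_{1,y}$ with $y=(y_1+sg)/(1+s)$, which is increasing and takes values in $[-1,\delta]$. This proves \eqref{dom}.
\end{proof}

\section{Proof of the main theorem}

Part (b) follows from proposition \ref{exist} and lemma \ref{basic}. Part (c) is proposition \ref{flex} with $W=V$, since a stable homotopy is in particular a formal one. A Hamiltonian mapping torus is $S^1\times M$ with the structure $(\omega+dH\wedge d\vt,d\vt)$, see [F], proposition 2.1. Scaling $H$ to zero is a stable homotopy, so (d) follows from proposition \ref{torus}.

It remains to prove injectivity in (a). Let $\omega_0,\omega_1$ be cohomologous stable forms with the same image in $\mathcal A(V)$. Apply proposition \ref{normal} to both, and make the two links disjoint by moving one structure with an isotopy. We obtain
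\[ \omega_i\simeq C\,d\alpha_i+\sigma_i,\qquad i=0,1, \]
where $\sigma_i$ is basic for $\alpha_i$ and is supported in the interior of a closed tubular neighborhood $U_i$ of a link, and $U_0\cap U_1=\emptyset$.

By lemma \ref{basic} there is a formal homotopy $J_t$ from $\alpha_0$ to $\alpha_1$. Choose $f:V\to[0,1]$ with $f=i$ near $U_i$, and put $J(x)=J_{f(x)}(x)$. This almost contact structure agrees with $\alpha_i$ near $U_i$. Deforming $f$ linearly to the constant $i$ shows that it is homotopic to $\alpha_i$ relative to a neighborhood of $U_i$. By theorem \ref{bem}(i), applied with $A=U_0\cup U_1$, there is a contact form $\alpha$ with the same two properties.

Both $\sigma_0$ and $\sigma_1$ are basic for $\alpha$, and they are cohomologous. Proposition \ref{flex} on the connected manifolds $V\setminus\Int U_i$ gives the first and the last of the relations
\[ C\,d\alpha_0+\sigma_0\;\simeq\;C\,d\alpha+\sigma_0\;\simeq\;C\,d\alpha+\sigma_1\;\simeq\;C\,d\alpha_1+\sigma_1, \]
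and lemma \ref{basic} gives the middle one. Hence $\omega_0\simeq\omega_1$. \hfill$\square$

\begin{proof}[Proof of corollary 1.1]
By theorem \ref{bem}(i), the formal class of the standard sphere contains an overtwisted contact form, and (c) applies. The contact homology algebra [P] of the standard sphere is nonzero, because the ball gives an augmentation. That of an overtwisted manifold is zero, by [Y] in dimension three and by [BK] and [CMP] in general.
\end{proof}

\end{document}
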